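\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dvg}{div}
\def\R{\mathbb{R}}
\def\e{\mathrm{e}}
\def\K{\mathcal{K}}
\def\Sy{\mathcal{S}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\fc{\mathfrak{c}}
\def\m{\mathbf{m}}
\def\wt{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Collapsing singularity models in mean convex MCF]{Angenent ovals and flying wings as singularity models in mean convex mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 11$, we construct a compact, immersed, mean convex mean curvature flow in $\R^{n+1}$ whose blow-up limits at the first singular time include the product of the Angenent oval with $\R^{n-1}$, as well as the products of all sufficiently wide flying wings with $\R^{n-2}$. In particular, a collapsing convex ancient solution which is not a soliton can model a singularity. The curvature blows up at a single point, at the rate $(T-t)^{-5/6}$.
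\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the convexity estimate of Huisken and Sinestrari \cite{HS}, the singularities of a compact, mean convex mean curvature flow, embedded or not, are modelled on locally convex ancient solutions. Convex ancient solutions are of two kinds. Those which sweep out all of space are \emph{noncollapsing}, while the others sweep out a slab and are \emph{collapsing}; see Wang \cite{Wa}, Bourni--Langford--Lynch \cite{BLL} and Brendle--Naff \cite{BN}. The first kind has now been classified \cite{BaLa}. It is the only kind which can occur at a singularity if the flow is embedded \cite{An,SW,Wh00,Wh03} or uniformly $(n-1)$-convex \cite{BLL}.

Without such a hypothesis, collapsing does occur: the Grim hyperplane models the cusp formed by a small loop \cite{Ang,AV95}. There are many other collapsing solutions, however. The simplest is the \emph{Angenent oval} $\{\cos\xi=\e^{t}\cosh x\}\subset\R^2$. For each $d>\pi$ there is the \emph{flying wing} of width $d$, the strictly convex unit speed translator in $\R^3$ which is a graph over a strip of width $d$ \cite{BLT2,HIMW}. There are also pancakes \cite{BLT1} and solutions emerging from polytopes \cite{BLT3}. Any description of high curvature regions of immersed flows must decide whether these are singularity models. For the oval, this is tied to the well-known question of whether blow-up limits are always self-similar (see \cite{CHH,Wh03}).

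We show that both the oval and flying wings occur. By a \emph{blow-up limit} we mean an ancient solution which is a smooth limit of parabolic rescalings of one fixed flow about a sequence of points tending to a singular point.

\begin{theorem}\label{thm:main}
For every $n\ge 11$ there is a compact, immersed, mean convex mean curvature flow $\{M_t\}_{t\in[t_0,0)}$ in $\R^{n+1}$ with the following properties.
\begin{enumerate}
\item\label{it:rate} The curvature stays bounded away from the origin, and $\max_{M_t}H$ is comparable to $|t|^{-5/6}$.
\item\label{it:oval} The product of the Angenent oval with $\R^{n-1}$ is a blow-up limit.
\item\label{it:wing} For every sufficiently large $d$, the product of the flying wing of width $d$ with $\R^{n-2}$ is a blow-up limit.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $n\ge 11$, a blow-up limit of a compact, immersed, mean convex flow at its first singular time need not be a soliton, and one singular point can have uncountably many pairwise dissimilar collapsing blow-up limits.
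\end{corollary}

Our examples are found by tuning finitely many parameters, and we do not expect them to be stable. The construction does not work when $n\le 10$, and we make no claim about those dimensions or about pancakes of higher dimension.

\subsection{The mechanism}
Take two nearly flat sheets $\xi=\pm\frac\pi2w(X)$, $X\in\R^n$, which may cross. Cut a hole where $w>0$ and join the sheets along its boundary by a rim of Grim Reapers. The rim moves with speed $1/w$. This is so fast that the sheets are almost frozen, and so the arrival time $T$ of the rim nearly solves the eikonal equation $|\nabla T|=w$. We choose
\[
w=x^2-a|y|^2+z^4,\qquad X=(x,y,z)\in\R\times\R^{n-2}\times\R,
\]
and send in two rims, from $x>0$ and from $x<0$.

The sheets are mean convex if $(n-2)a>1$. On the other hand, the rims must reach the origin before they touch $\{w=0\}$ anywhere else. The Jacobi equation along the $x$-axis is $(x^2J')'=-2aJ$, which is nonoscillatory only if $a\le\frac18$. The two conditions are compatible exactly when $n\ge11$.

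We arrange that the rims meet on the $z$-axis at time $-\lambda z^6$, for a small $\lambda>0$. They therefore close up like a zipper, whose tips run towards the origin. Ahead of a tip two Grim Reapers collide almost head on, and this produces the oval. Off the $z$-axis they collide at an angle, and this produces the wings.

\subsection{Remarks on related work}
The starting point for this paper is \cite{BLL}, which identifies collapsing singularity models as an obstacle in the study of immersed flows and rules them out under $(n-1)$-convexity. The only collapsing convex singularity model of a compact mean convex flow which we know of in the literature is the Grim hyperplane. The self-similarity conjectures in \cite{CHH,Wh03} concern embedded flows, and Theorem \ref{thm:main} does not contradict them.

The combination of a formal solution, barriers and a topological shooting argument goes back to Vel\'azquez \cite{Ve} and Angenent--Vel\'azquez \cite{AV97}; see also \cite{CLSZ,LZ,St}. In those works the singularity is organised around a shrinker or a minimal cone. Here the rims stay at distance $|t|^{1/3}\gg|t|^{1/2}$ or more from the singular point, so parabolic rescaling about it shows only a double hyperplane. Our superposition of the two rims imitates the explicit formula for the oval.

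\subsection{Outline}
Section \ref{sec:prelim} solves the eikonal equation. We build an approximate solution in Section \ref{sec:approx} and surround it by barriers in Section \ref{sec:barriers}. Section \ref{sec:curvature} shows that a flow trapped between the barriers stays smooth, and Section \ref{sec:shooting} finds a flow which is trapped until time zero. Theorem \ref{thm:main} is deduced in Section \ref{sec:models}.

\section{Preliminaries}\label{sec:prelim}

Fix $n\ge11$. We write points of $\R^{n+1}$ as $(X,\xi)$, with $X=(x,y,z)$ as above, and set $X'\doteqdot(y,z)$. The gradients in $(X,\xi)$, $X$ and $X'$ are $D$, $\nabla$ and $\nabla'$. Let
\[
w\doteqdot x^2-a|y|^2+z^4,\qquad\rho\doteqdot(x^2+|y|^2+z^4)^{1/2},\qquad L\doteqdot(\log\rho)^2 .
\]
Homogeneity refers to the dilations $(x,y,z)\mapsto(kx,ky,k^{1/2}z)$. All of our constructions are invariant under orthogonal transformations of $y$ and under $z\mapsto-z$. We fix a smooth nonincreasing function $\beta$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

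Parameters will be fixed in the order $a,\Lambda,\lambda,N,N_1,N_2,C_0,\Lambda_1,C_1,\delta,r,t_0$. We work where $\rho\le Cr$ and $t_0\le t\le0$, and $o(1)$ denotes a quantity which is made small by taking $r$, and then $|t_0|$, small. We write $O(\rho^{d-})$ for a quantity which is $O(\rho^{d-\epsilon})$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(\rho^d)$ for every $d$.

The first lemma provides the leading order motion of a single rim. We call the integral curves of $\nabla_{x,y}\Theta$ \emph{rays}.

\begin{lemma}[The eikonal equation]\label{lem:eikonal}
There are $a\in(\frac19,\frac18)$, a dilation invariant, relatively closed set $\K\subset\R^n\setminus\{0\}$ containing $\{x\ge0,\,y=0\}\setminus\{0\}$, and a function $\Theta$, smooth near $\K$ and homogeneous of degree $3$, with the following properties on $\K$. Here $\alpha>\frac12$ solves $\alpha(1-\alpha)=2a$.
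\begin{enumerate}
\item $|\nabla_{x,y}\Theta|=w\ge c\rho^2$, $\Theta(x,0,z)=-\frac13x^3-xz^4$, and $\Theta>0$ on $\partial\K$.
\item $\Theta_x\le-c\rho^2$ and $y\cdot\nabla_y\Theta\ge c\rho|y|^2$. Near the positive $x$-axis, $\nabla_y\Theta=\alpha xy\big(1+O((|y|^2+z^4)/x^2)\big)$.
\item $\K$ is preserved by increasing $x$ and by moving backwards along rays. There is a smooth map $\fc:\K\to\R^{n-2}$, homogeneous of degree $1+\alpha$ and constant along rays, such that $(x,\fc,z)$ are coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
We first take $a=\frac19$, so that $\alpha=\frac23$. Regard $y\ge0$ as a scalar and $b\doteqdot z^2$ as a parameter. The rays will be geodesics of $w^2(dx^2+dy^2)$. Write $(-\cos\phi,\sin\phi)$ for the unit tangent, $\nu=(\sin\phi,\cos\phi)$ for the normal, and a prime for the derivative in Euclidean arclength. The geodesic and Jacobi equations give
\begin{gather*}
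w\phi'=w_\nu=2x\sin\phi-2ay\cos\phi,\qquad(w\sin\phi)'=-2ay,\\
(wJ')'=VJ,\qquad V\doteqdot w_{\nu\nu}-2w_\nu^2/w .
\end{gather*}

\emph{Step 1.} As functions of $-\log x$, the quantities $Y=y/x$, $\Sigma=\tan\phi$ and $B=b^2/x^2$ satisfy
\[
\dot Y=Y+\Sigma,\qquad\dot\Sigma=\frac{(1+\Sigma^2)(2\Sigma-2aY)}{1-aY^2+B},\qquad\dot B=2B .
\]
The eigenvalues at the origin are $2-\alpha<1+\alpha<2$. The strong unstable manifold belonging to the last two is a smooth graph $\Sigma=Y(\alpha+O(Y^2+B))$. It gives a family of geodesics which foliates a conical neighbourhood of the positive $x$-axis and is smoothly labelled by $\fc\doteqdot\lim_{x\to\infty}x^\alpha y$. By the geodesic equation, $w(-\cos\phi\,dx+\sin\phi\,dy)$ is closed. Let $\Theta$ be its primitive with the required values on $\{y=0\}$, continued along the rays by $\Theta'=w$. Let $J$ be the Jacobi field obtained by varying $\fc$.

\emph{Step 2.} We continue the rays until $\Theta=0$. By scaling, let $b\in\{0,1\}$. Set $w_0\doteqdot x^2+b^2$ and $v\doteqdot x/\sqrt{w_0}$, and fix $x_0>0$. Suppose that every ray with $0<\fc\le\fc_1$ reaches $x=x_0$, and until then satisfies
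\begin{equation}\label{eq:rays}
\Theta\le0,\qquad y\le2\sqrt{w_0},\qquad0\le\phi\le\tfrac\pi2,\qquad J\ge0 .
\end{equation}
Then $w\ge\frac59w_0$ and $\Theta(x,y)=\Theta(x,0)+\int_0^yw\sin\phi\,dy$. We claim that all the inequalities in \eqref{eq:rays} except the first are strict.

(a) The function $(x,y)\cdot\nabla\Theta-3\Theta-2b^2x$ has derivative $-2b^2(1-\cos\phi)\le0$ along a ray, and is $O(xy^2)=O(x^{-1/3})$ at infinity. So it is nonpositive. If $\phi=\frac\pi2$ at some point, then $yw\le2b^2x$ there, which gives $b=1$ and $y\le\frac95$. Up to that point we therefore have $w\ge x^2+\frac{16}{25}$, and so $2x/w\le\frac54$. Hence $y\le\frac54$ and $d\phi/dy\le\frac54$. This gives $\phi\le\frac{25}{16}<\frac\pi2$, a contradiction.

(b) The functions $q\doteqdot\tan\phi/y$ and $K\doteqdot(1+v)/(3\sqrt{w_0})$ satisfy
\begin{align*}
-\frac{dq}{dx}&=(1+\tan^2\phi)\frac{2xq-2a}{w}-q^2,\\
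-\frac{dK}{dx}&=\frac{2xK-2a}{w_0}-K^2-\frac{v(1-v)}{9w_0}.
\end{align*}
As long as $xq>a$, it follows that $-\frac d{dx}(q-K)\ge(\frac{2x}{w_0}-q-K)(q-K)$. At infinity the coefficient is $(\frac23+o(1))/x$ while $q-K=O(1/x)$, so $q\ge K$. Since $xK>a$ for $x\ge0.3b$, we obtain $q\ge K$ and $w_\nu>0$ for all $x\ge0.3b$. On the ray $\fc=0$, where $q=J'/J$, no sign condition is needed, and $q\ge K$ for all $x\ge0$. In particular \eqref{eq:rays} holds when $\fc_1$ is small.

(c) For $x\ge0.3b$ we have $K\sqrt{w_0}\ge k\doteqdot0.42$. If $y=2\sqrt{w_0}$, then
\[
\int_0^yw\sin\phi\,dy\ge\frac{14}9\frac{k\,w_0^{3/2}}{\sqrt{1+4k^2}}>\frac{w_0^{3/2}}2>\big(v-\tfrac23v^3\big)w_0^{3/2}=-\Theta(x,0),
\]
which is impossible. Now let $b=1$. At $x=0.3$ we have $K\ge0.4$, so the integral up to $y=1.4$ would exceed $0.33$, whereas $-\Theta(0.3,0)=0.309$. Thus $y<1.4$ there. The rest of the ray has length at most $\frac95\cdot0.309<0.56$, so $y<2$ on it.

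(d) Let $b=1$ and let $P_1$ be the value of $w\sin\phi$ at $x=0.3$. By (b) and (c), $P_1\ge0.3y$ there. Afterwards $y'\le\frac95P_1$, so $y\le4.4P_1$. Hence $w\sin\phi$ drops by at most $\frac29\cdot4.4\cdot0.56\,P_1<P_1$, and $\phi$ stays positive.

(e) Dilating the ray shows that $Z\doteqdot(x,y)\cdot\nu>0$ satisfies $(wZ')'=VZ-2b^2w_\nu/w$. The Wronskian $w(J'Z-JZ')$ vanishes at infinity, and is nondecreasing until $w_\nu$ first vanishes. Up to that point, $J>0$ and $J'/J\ge Z'/Z$. At that point $Z'=0$, and (b) shows that $b=1$ and $x<0.3$. Afterwards $|w_\nu|\le\max\{0.6\sin\phi,\frac49\}$, so $V\ge-1$. Thus $\Xi=wJ'/J$ is initially nonnegative and satisfies $\Xi'\ge-1-\frac95\Xi^2$. It stays finite over a length $0.56$, so $J>0$.

\emph{Step 3.} By Step 2 we may increase $\fc_1$ until $\Theta=0$ at $x=x_0$. This must happen, because rays with large $\fc$ reach large $y$. So the rays foliate a set $\K_0=\{x\ge0,\ y\le y_*(x,b)\}$, compact modulo dilations, with $\Theta=0$ at $y=y_*$. On $\K_0$, the quantities $w$, $-\Theta_x$, $\Theta_y/y$ and $J$ are positive. By smooth dependence, the same holds on a neighbourhood of $\K_0$, with $\Theta>0$ off $\K_0$. Let $\K$ be the part of this neighbourhood where $\Theta\le\epsilon\rho^3$. For small $\epsilon$, the function $\Theta-\epsilon\rho^3$ increases along rays and decreases in $x$, which gives (3). All these conditions are open, so they persist when $a$ is slightly larger than $\frac19$.
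\end{proof}

We fix this $a$. Since $n\ge11$, we have $\Delta w(0)=2-2(n-2)a<0$.

Let $\Sy^d$ be the space of smooth functions $f(X,\tau)$, defined for $X\in\K$ with $\rho$ small and $0\le\tau\le3L$, such that
\[
\partial_\tau^i\nabla_{x,y}^j\partial_z^kf=O(\rho^{(d-j-k/2)-})\quad\text{for all }i,j,k .
\]
Set $P\doteqdot\nabla_{x,y}\Theta/w$.

\begin{lemma}\label{lem:transport}
For every $F(X)\in\Sy^d$ there is $f(X)\in\Sy^{d+1}$ with $P\cdot\nabla f=F$.
\end{lemma}

\begin{proof}
Write $F=\sum F_R$, where $R$ runs over small dyadic numbers and $F_R$ is supported where $\rho\approx R$. Let $f_R$ be the integral of $F_R$ along the rays, starting from infinity. It vanishes for $\rho\ge CR$ and satisfies the required estimates for $\rho\approx R$. For $\rho\le R/C$, it is a function of $(\fc/R^{1+\alpha},z/R^{1/2})$ alone, all of whose derivatives are $O(R^{(d+1)-})$. Subtract from $f_R$ the terms of its Taylor series in $(\fc,z)$ of homogeneity less than $d+1$; these are constant along rays. For $\rho\le R$ the result is $O(R^{-\epsilon}\rho^{d+1})$. For $\rho\ge R$ it is $O(R^{d+1-\epsilon}(\rho/R)^{d'})$ with a fixed $d'<d+1$. The corresponding bounds hold for derivatives, so we may sum over $R$.
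\end{proof}

\section{An approximate solution}\label{sec:approx}

\subsection{The ansatz}
Given functions $W$ and $E\ge0$ of $(X,t)$, consider the hypersurfaces
\begin{equation}\label{eq:ansatz}
\xi=\pm W\arccos E,\qquad E\le1 .
\end{equation}
Where $E$ vanishes, they consist of two sheets, which may cross. These move by mean curvature if
\[
\mathcal M[W]\doteqdot W_t-\Delta W+\frac{\nabla^2W(\nabla W,\nabla W)}{4/\pi^2+|\nabla W|^2}
\]
vanishes. On the support of $E$ we shall have $W\approx w>0$. There the hypersurface is the zero set of
\[
\Phi\doteqdot\cos\zeta-E,\qquad\zeta\doteqdot\xi/W\in[-\tfrac\pi2,\tfrac\pi2],
\]
and the sheets are joined along the \emph{rim} $\{E=1\}$. We use the normal which points out of $\{\Phi>0\}$, that is, upwards on the sheet with the sign $+$.

Let $\nu$ be a unit vector parallel to $D\Phi$ (any unit vector, if $D\Phi=0$). Write $\tr$ and $D^\top$ for the trace and the gradient over $\nu^\perp$. Then $H=-\tr D^2\Phi/|D\Phi|$, and $\mathcal N\doteqdot\Phi_t-\tr D^2\Phi$ is $|D\Phi|$ times the excess of $H$ over the inward speed. Differentiating $W\zeta=\xi$ twice and using $\sin\zeta\,D^\top\zeta=-D^\top E$ gives
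\begin{equation}\label{eq:H}
-\tr D^2\Phi=E|D^\top\zeta|^2+\tr\nabla^2E+\frac{2D^\top E\cdot D^\top W}W-\frac{\zeta\sin\zeta}W\tr\nabla^2W .
\end{equation}
This is even in $\zeta$, and hence smooth in $E=\cos\zeta$. So we can write
\begin{equation}\label{eq:split}
\mathcal N=\frac{\zeta\sin\zeta}W\,\mathcal M[W]+w^{-2}\mathcal R .
\end{equation}
Wherever $D\Phi\neq0$, the term $\mathcal R$ is a smooth function of
\[
j(E)\doteqdot(E,w\nabla E,w^2\nabla^2E,w^2E_t)\quad\text{and}\quad j(W)\doteqdot(W/w,\nabla W,w\nabla^2W),
\]
and it vanishes when $j(E)=0$.

If $E=\e^{-\psi}$ and $p\doteqdot w\nabla\psi\ne0$, it follows that $\mathcal R=EG$, where $G-w^2\psi_t$ is a smooth function of $E\in[0,1]$, $p$, $w^2\nabla^2\psi$ and $j(W)$. When $j(W)=(1,0,0)$,
\begin{equation}\label{eq:G}
G=w^2\psi_t-w^2\Delta\psi+\frac{|p|^2+E^2w^2\nabla^2\psi(p,p)}{1-E^2+E^2|p|^2}.
\end{equation}

\subsection{One rim}
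Fix $\lambda>0$ small and set $T_*\doteqdot\Theta-\lambda z^6$. Let $N$ be large, let $N_1\ge3N+10$, and let $N_2\ge3N_1$ be an integer. Solving for Taylor coefficients in $t$, we find a smooth function $W$, even in $x$, with
\[
W(X,0)=w\qquad\text{and}\qquad\mathcal M[W]=O(|t|^{N_2}).
\]

\begin{proposition}\label{prop:formal}
There are $T(X)\in T_*+\Sy^4$ and $g\in\Sy^1$ with $g(X,0)=0$ such that, for
\[
\psi(X,t)\doteqdot\tau+g(X,\tau),\qquad\tau\doteqdot\frac{T(X)-t}{w^2},
\]
the residual $G$, regarded as a function of $(X,\tau)$, lies in $\Sy^{N_2}$.
\end{proposition}

\begin{proof}
For any such $T$ and $g$ we have $t=T-w^2\tau\in\Sy^3$. So, modulo $\Sy^1$,
\begin{equation}\label{eq:jets}
j(W)=(1,0,0),\quad w^2\psi_t=-1,\quad p=\nabla T_*/w,\quad|p|=1,\quad w^2\nabla^2\psi=0 .
\end{equation}
Here we used $\partial_zT_*/w\in\Sy^{1/2}$. By \eqref{eq:G}, $G\in\Sy^1$.

Suppose that $G\in\Sy^d$ with $d\ge1$, and add $\dot T\in\Sy^{d+3}$ to $T$ and $\dot g\in\Sy^d$ to $g$. By \eqref{eq:G} and \eqref{eq:jets}, the change in $G$ modulo $\Sy^{d+1}$ is
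\begin{equation}\label{eq:lin}
(1-2E^2)\dot g_\tau-(1-E^2)\dot g_{\tau\tau}+(1-E^2)q,\qquad q\doteqdot2P\cdot\nabla\dot T/w,
\end{equation}
where we may take $E=\e^{-\tau}$. With $\mu\doteqdot E\sqrt{1-E^2}$, this equals $-G$ precisely when
\[
(\mu\dot g_\tau)_\tau=\mu\Big(q+\frac G{1-E^2}\Big).
\]
Define $q(X)\in\Sy^d$ by requiring the right hand side to have integral zero over $[0,3L]$. Lemma \ref{lem:transport} then provides $\dot T$. Integrating from $0$ shows that $\dot g_\tau$ is smooth at $\tau=0$, since $\mu/\sqrt\tau$ is smooth and positive there. Integrating from $3L$ gives the bounds defining $\Sy^d$ for $\tau\ge1$. Now $G\in\Sy^{d+1}$, and we iterate.
\end{proof}

\subsection{Two rims}
Extend $g$ smoothly to $\tau<0$ with the same bounds, so that $\psi<0$ there. Set
\begin{equation}\label{eq:E}
E_1\doteqdot\beta(\psi/L)\,\e^{-\psi},\qquad E_2(x,X',t)\doteqdot E_1(-x,X',t),\qquad E\doteqdot E_1+E_2 .
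\end{equation}
For small $\lambda$, $E_1$ vanishes near $\partial\K$, and we extend it by zero. We write $\psi_j$ and $p_j$ for the quantities belonging to $E_j$. The approximate solution $\wt M_t$ is defined by \eqref{eq:ansatz}. Set $Q\doteqdot|X'|^2+|t|$. Since $T\approx-\frac13x^3$ near the $x$-axis,
\begin{equation}\label{eq:scales}
c|t|\le\rho^3\le CQ\quad\text{and}\quad Q\le C\rho\qquad\text{wherever }0<E\le1 .
\end{equation}

To describe the collision of the rims, define, for $(0,X')\in\K$,
\[
T_0(X')\doteqdot T(0,X'),\qquad s\doteqdot\frac{t-T_0}{z^8},\qquad\vartheta\doteqdot\Big(\frac{|y|^2}{z^4}+|z|^{3/2}\Big)^{1/2}.
\]
Set $s=-\infty$ for other $X'$, and let $L_0\doteqdot(\log z^2)^2$. By Lemma \ref{lem:eikonal}, where $s\ge-2L_0$ we have $\vartheta=O(\sqrt\lambda)$ and $\nabla'T_0=O(\vartheta z^4)$. More precisely,
\begin{equation}\label{eq:T0}
\begin{aligned}
\nabla_yT_0&=Kz^2y+O(|z|^{6-}),\quad\text{where }c\le K\le C,\\
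\partial_zT_0&=-6\lambda z^5+O(|y|^2|z|)+O(|z|^{7-}).
\end{aligned}
\end{equation}
In particular $|\nabla'T_0|\ge c\lambda|z|^5$. Constants in terms of the form $O(\vartheta^k)$ will never depend on $\lambda$.

On $\wt M_t$ we have $\psi_1,\psi_2\ge0$. Since $T_x\le-c\rho^2$, points of $\wt M_t$ at which $s\ge-2L_0$ or $E_1E_2\ne0$ satisfy $|x|\le CLz^4$. At such points $\rho\approx z^2$, $w=z^4(1+O(\vartheta^2))$, and Taylor expansion in $x$ gives
\begin{equation}\label{eq:collision}
\begin{aligned}
\psi_1+\psi_2&=-2s(1+O(\vartheta^2))+o(1),\\
p_j&=\big((-1)^j+O(\vartheta^2),\ \nabla'T_0/w+O(\rho^{1-})\big).
\end{aligned}
\end{equation}
If moreover $s\ge-3$, then $|x|\le Cw$, $E\ge c$, and
\begin{equation}\label{eq:tip}
\begin{aligned}
w^2D^2\Phi&=-E(e_x\otimes e_x+e_\xi\otimes e_\xi)+O(\vartheta),\\
w^2\nabla'\Phi&=E\,\nabla'T_0+O(\rho^{3-}).
\end{aligned}
\end{equation}

\subsection{Closing up}
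Suppose that $E$ has the form \eqref{eq:E} for some $\psi$ with $|p|=1+o(1)$ and $w^2\nabla^2\psi=o(1)$. Then \eqref{eq:ansatz} is mean convex wherever it is regular. Indeed, where the cut-offs equal one, the first two terms in \eqref{eq:H} add up to
\[
w^{-2}\sum_jE_j\big(|e_\xi^\top|^2+|p_j^\top|^2+o(1)\big)\ge(1-o(1))E/w^2,
\]
because $p_j\perp e_\xi$. The third term is $o(E/w^2)$. The last is at least $(c\,\zeta\sin\zeta-CE)/w$, because $\Delta w(0)<0$. The cut-offs contribute negligible errors, and where $E$ vanishes $H=-\frac\pi2\Delta w(0)+o(1)$.

Regularity can only fail where $\xi=0$ and $E_1p_1+E_2p_2=0$, which forces $E_j=\frac12+o(1)$. For $\wt M_t$ this is excluded by \eqref{eq:T0} and \eqref{eq:tip}. Let $\B_r\doteqdot\{\rho\le r,\ |\xi|\le r\}$.

\begin{lemma}\label{lem:closing}
For small $r$ there is a compact hypersurface $M_*$ which agrees with $\wt M_0$ in $\B_{2r}$, has the same symmetries, and is smoothly immersed and mean convex away from the origin.
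\end{lemma}

\begin{proof}
Let the graph of $u_0$ be the top cap of the round sphere which is tangent to the graph of $\frac\pi2w$ at the origin and has the same mean curvature there. Then $\frac\pi2w-u_0$ is a harmonic quadratic up to $O(|X|^4)$. Adding $\beta(3+k^{-1}\log|X|)(\frac\pi2w-u_0)$ to $u_0$ changes $H$ by $O(1/k)$. So there is a mean convex sphere which agrees with the graph of $\frac\pi2w$ near the origin. We shall join it to its mirror image in $\{\xi=0\}$.

Let $\Gamma$ be smooth, equal to zero on $[0,3]$ and unbounded, with $\Gamma'>0$ on $(3,\infty)$. Set $\hat T\doteqdot T+\Gamma(\rho/r)\rho^3$. Then $\{\hat T\le0\}\subset\{\rho\le Cr\}$. After dilation, $r^{-3}\hat T$ converges as $r\to0$ to $T_*+\Gamma(\rho)\rho^3$. Zero is a regular value of this function and of its restriction to $\{x=0\}$. Where $\Gamma>0$ this follows by differentiating along the dilations, and where $\Gamma=0$ it follows from Lemma \ref{lem:eikonal}. So, for $\rho\ge2r$, we have $|\nabla\hat T|\ge cr^{5/2}$ near $\{\hat T=0\}$ and $|\nabla'\hat T|\ge cr^{5/2}$ near $\{\hat T=0,\,x=0\}$. Also $|\nabla^k\hat T|\le C_kr^{3-k}$.

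For $\rho\ge3r$ replace $\psi(\cdot,0)$ by $\hat T/(w|\nabla\hat T|)$. For $2r\le\rho\le3r$ the two functions agree modulo $\Sy^1$, and we interpolate between them. Where $0\le\psi\le2L$ we then have
\[
p=\frac{\nabla\hat T+O(r^{3-})}{|\nabla\hat T|}\qquad\text{and}\qquad w^2\nabla^2\psi=O(r^{1/2-}).
\]
If $E_1$ and $E_2$ are both close to $\frac12$, then $|x|\le Cr^2$. The $X'$-components of $p_1$ and $p_2$ then point in almost the same direction, namely that of $\nabla'\hat T(0,X')$. So the hypersurface is regular, and hence mean convex. For $\rho\ge Cr$ it coincides with the two spheres.
\end{proof}

\section{Barriers}\label{sec:barriers}

We next perturb $\wt M_t$ to obtain an outer and an inner barrier. Let $F_N$ be smooth, positive and nondecreasing, with $F_N(v)=(v-C_0)^N$ for $v\ge2C_0$. Set
\[
\chi\doteqdot\e^{-|t|^{1/5}}|t|^NF_N\Big(\frac{|X'|^2}{|t|}\Big),\qquad\eta\doteqdot\e^{-|t|^{1/5}}|t|^{N_1}F_{N_1}\Big(\frac{|X|^2}{|t|}\Big).
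\]
Then $\chi\approx Q^N$, and $\nabla\chi$ is a nonnegative multiple of $X'$. The exponential factor contributes $\frac15|t|^{-4/5}\chi$ to $\chi_t$. Given $C$, we can therefore choose $C_0$ so that, for $\gamma\in[\frac12,2]$, any $C'$ and small $|t|$,
\begin{equation}\label{eq:weight}
\gamma\chi_t-C|\nabla^2\chi|-C'|t|^{-3/4}Q^N\ge
\begin{cases}cQ^{N-1}&\text{if }|X'|^2\ge2C_0|t|,\\-C''Q^{N-1}&\text{otherwise.}\end{cases}
\end{equation}
The analogous statement holds for $\eta$.

To handle the collision, let $\ell(v)\doteqdot\log(1+\e^v)$, $k^+\doteqdot\frac12$, $k^-\doteqdot4$, and
\[
\kappa^\pm(X',t)\doteqdot z^8\beta(-s/L_0)\Big[\Lambda\vartheta^2\ell\Big(\frac s2\Big)+k^\pm\vartheta\,\ell\Big(\frac{s+2}\vartheta\Big)\Big].
\]
For $k=1,2$ and $-2L_0\le s\le3$ we have $|\nabla^ks|\le C(\vartheta/z^4)^k$ and $|\nabla^k\vartheta|\le C\vartheta^{1-k}z^{-2k}$. Since $\vartheta^2\ge|z|^{3/2}$, it follows that, up to negligible errors,
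\begin{equation}\label{eq:kappa}
z^{-4}\big(\kappa^\pm+|\nabla\kappa^\pm|\big)+|\nabla^2\kappa^\pm|\le C\vartheta\,\kappa^\pm_t\qquad\text{for }s\le3,
\end{equation}
with $C$ independent of $\Lambda$ and $\lambda$. Note also that
\begin{equation}\label{eq:kappasmall}
\kappa^\pm=O(\vartheta^2z^8)\qquad\text{for }s\le-\tfrac94 .
\end{equation}

The barriers are given by \eqref{eq:ansatz} and \eqref{eq:E}, with
\[
W^\pm\doteqdot W\pm\eta,\qquad\psi^\pm(X,t)\doteqdot\big(1\pm\Lambda_1|t|^{N-1}\big)\,\psi\big(X,\,t\mp\chi\mp\kappa^\pm\big).
\]
We write $u^\pm\doteqdot W^\pm\arccos E^\pm$. The barriers have no points with $s>3$. They satisfy \eqref{eq:scales}, since $\kappa^\pm\le C\lambda z^6$.

\begin{proposition}\label{prop:barriers}
For suitable $\Lambda,\lambda,C_0,\Lambda_1$ and $C_1$, the following hold in $\B_r$.
\begin{enumerate}
\item $\pm\mathcal M[W^\pm]>0$ outside the \emph{sheet core} $\{|X|^2\le2C_0|t|\}$.
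\item On the support of $E^\pm$, we have $\pm\mathcal N^\pm>0$ outside the \emph{rim core} $\{|X'|^2\le C_1|t|,\ E^\pm\ge\frac12\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Outside the sheet core, the analogue of \eqref{eq:weight} gives
\begin{equation}\label{eq:sheetbarrier}
\pm\mathcal M[W^\pm]\ge\eta_t-C\big(|\nabla^2\eta|+|\nabla\eta|+|t|^{N_2}\big)\ge c(|X|^2+|t|)^{N_1-1}.
\end{equation}
By \eqref{eq:scales}, $E^\pm$ vanishes on the sheet core.

\emph{One rim.} Let $h\doteqdot\mp(\chi+\kappa^\pm)$ and $\gamma\doteqdot1+g_\tau=1+o(1)$. We compare $\psi(X,t+h(X',t))$ with $\psi$ evaluated at the time $t+h$. The arguments $w^2\psi_t$, $p$ and $w^2\nabla^2\psi$ of $G$ change by
\[
-\gamma h_t,\qquad-\gamma\nabla h/w,\qquad-\gamma\nabla^2h+O(\rho^{-1-})|\nabla h|+O(\rho^{-3-})|\nabla h|^2,
\]
and $j(W)$ changes by $O(|h|/w+\rho^{N_1-2})$. By \eqref{eq:G} and \eqref{eq:jets}, $\partial_pG=2(1-E^2)\nabla T_*/w+O(\rho^{1-})$. So the new value of $G$ is
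\begin{multline*}
-\gamma h_t-2(1-E^2)\frac{\nabla T_*\cdot\nabla h}{w^2}\\
+O\big(|\nabla^2h|+\rho^{-1-}|\nabla h|+\rho^{-4}|\nabla h|^2+\rho^{-2}|h|+\rho^{N_1-2}\big).
\end{multline*}
As in \eqref{eq:lin}, the factor $1\pm\Lambda_1|t|^{N-1}$ adds $\pm\Lambda_1|t|^{N-1}(1-2E^2)+o(Q^{N-1}+\kappa_t^\pm)$. Its time derivative is included in this error, since $w^2L=o(Q)$.

By \eqref{eq:kappa}, $\kappa_t^\pm$ dominates all other terms involving $\kappa^\pm$ when $\lambda$ is small. By Lemma \ref{lem:eikonal}, $\nabla_yT_*\cdot\nabla_y\chi\ge0$, and $\partial_zT_*\,\chi_z/w^2=O(\rho^{-2}Q^N)$. Also $\rho^{-1-}|\nabla\chi|\le o(Q^{N-1})+C\rho^{-2.2}Q^N$, and $\rho^{-2.2}\le C|t|^{-3/4}$ by \eqref{eq:scales}. Therefore
\begin{multline*}
\pm G^\pm\ge\gamma\chi_t-C|\nabla^2\chi|-C'|t|^{-3/4}Q^N\\
+\Lambda_1|t|^{N-1}(1-2E^2)+\tfrac12\kappa^\pm_t-o(Q^{N-1}).
\end{multline*}
Choose $C_0$ as in \eqref{eq:weight}. Then choose $\Lambda_1$ large to deal with the points where $E\le\frac12$, and finally choose $C_1$ large. Outside the rim core we obtain
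\begin{equation}\label{eq:rimbarrier}
\pm G^\pm\ge cQ^{N-1}+\tfrac12\kappa^\pm_t .
\end{equation}
By \eqref{eq:split}, \eqref{eq:sheetbarrier} and \eqref{eq:rimbarrier}, $\pm\mathcal N^\pm$ is bounded below by a power of $\rho$ where only one rim is present. This absorbs the negligible errors caused by the cut-offs.

\emph{Two rims, $s\le-2$.} By \eqref{eq:collision}, $E_1E_2\le\min\{\e^{-3},C\e^s\}$, and $w^2|D\Phi|^2=1-4E_1E_2+O(\vartheta)\ge c$. The last bound persists when $j(E_1)$ and $j(E_2)$ are multiplied by factors in $[0,1]$. Hence
\[
\mathcal R=E_1G_1+E_2G_2+E_1E_2\,\Xi,
\]
where $\Xi$ is a smooth function of $E_j$, $p_j$, $w^2\nabla^2\psi_j$ and $j(W)$. When $\nabla^2\psi_j=0$ and $j(W)=(1,0,0)$, it is even in the $X'$-components of $(p_1,p_2)$. If also $p_j=(-1)^je_x$, then \eqref{eq:H} gives $\mathcal R=E-w^2E_t$, so $\Xi=0$. By \eqref{eq:collision} and \eqref{eq:kappa}, it follows that $\Xi=O(\vartheta^2+\vartheta\kappa_t^\pm)$.

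Now $E_1E_2\le C\e^{s/2}E$, and $\kappa_t^\pm\ge\frac14\Lambda\vartheta^2\e^{s/2}$ for $s\ge-L_0$. So the last term in \eqref{eq:rimbarrier} absorbs $E_1E_2\Xi$ if $\Lambda$ is large and $\lambda$ is small. For $s\le-L_0$, $E_1E_2$ is negligible.

\emph{Two rims, $s\ge-2$.} Here $E\ge c$, and by \eqref{eq:kappa} the first formula in \eqref{eq:tip} holds for the barriers. For every unit vector $\nu$, with $X'$-component $\nu'$, we find
\[
w^2\mathcal N^\pm=E\big(|\nu'|^2\pm\kappa_t^\pm\big)+O(\vartheta).
\]
This has the required sign, since $\kappa_t^+\ge\frac14$ and $\kappa_t^-\ge2$.
\end{proof}

\section{Curvature estimates}\label{sec:curvature}

Let $\Pi_1(X)$ and $\Pi_2(X')$ be polynomials with the symmetries of $W$, of degrees less than $2N_1$ and $2N$, and with coefficients $O(\delta)$. In $\B_r$, define $M_{t_0}$ by \eqref{eq:ansatz} and \eqref{eq:E}, with $W$ and $\psi$ replaced by
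\[
W(X,t_0)+|t_0|^{N_1}\Pi_1\big(X/\sqrt{|t_0|}\big)\quad\text{and}\quad\psi\Big(X,\ t_0-|t_0|^N\Pi_2\big(X'/\sqrt{|t_0|}\big)\Big).
\]
Away from the origin, this converges smoothly to $M_*$ as $t_0\to0$, so we can join it to $M_*$ in $\B_{2r}\setminus\B_r$. By the discussion preceding Lemma \ref{lem:closing}, $M_{t_0}$ is a compact, smoothly immersed, mean convex hypersurface. Let $M_t$ be its mean curvature flow. By the maximum principle, $H>0$ and $|A|\le CH$, where $C$ may depend on $M_{t_0}$.

We say that the flow is \emph{trapped} at time $t$ if the following hold.
\begin{itemize}
\item[--] $M_t\cap\B_r=\{\xi=\pm u(X,t)\}$, where $u$ is defined on a closed domain in $\{\rho\le r\}$, is smooth in its interior, and vanishes on its relative boundary (the rim).
\item[--] $u^-\le u\le u^+$, where each function is $-\infty$ off its domain, and $u\ge0$ on the part of its domain where $u^-=-\infty$.
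\end{itemize}
It is \emph{strictly trapped} if, in addition, the graph of $u$ does not meet those of $u^\pm$. For small $\delta$, this is the case at time $t_0$. In the rest of this section, we assume that the flow is trapped on $[t_0,t_1)$, with $t_1\le0$. The estimates do not depend on $t_1$.

\begin{lemma}\label{lem:outer}
Outside $\B_{r/2}$, $M_t$ converges smoothly to $M_*$ as $t_0\to0$, uniformly in $t$.
\end{lemma}

\begin{proof}
Near each point with $\rho=r/4$, either a single sheet, or both sheets together with the rim, form a properly embedded flow in a ball of fixed radius. Its initial slice is uniformly smooth. So White's local regularity theorem \cite{Wh05} bounds the curvature there when $|t_0|$ is small. The maximum principle for $|A|^2$ then bounds the curvature outside $\B_{r/4}$, and the claim follows from the derivative estimates of \cite{EH}.
\end{proof}

\begin{lemma}\label{lem:regular}
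Let $\varrho\doteqdot\rho^2+|t|^{2/3}$. At points of $M_t\cap\B_r$ with $s\le-\frac52$, the $k$-th derivative of $A$ is bounded by $C_k\varrho^{-k-1}$, where $C_k$ is independent of $\lambda$. Near such points, $M_t$ is a small normal graph over $\wt M_t$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:outer} we may assume that $\rho\le3r/4$. On a parabolic ball of radius $c\varrho$, the approximate solution has bounded geometry at scale $\varrho$. By \eqref{eq:kappasmall}, the barriers lie within distance $C\lambda\varrho$ of it. Within a time $c\varrho^2$ of $t_0$, we argue as in Lemma \ref{lem:outer}. At later times, where $E\le\frac12$, the interior estimates for graphs \cite{EH,ES} apply to $u$.

Where $E\ge\frac12$, the flow locally bounds the region $\{|\xi|<u\}$, and $\wt M_t$ moves with speed comparable to $1/w$. So a ball of radius $c'w$ about the point lay inside this region a little earlier. The part of the ball now outside the region is foliated by mean convex time slices, so the region is outward minimising in the ball \cite{Wh00}. Since $M_t$ lies in a thin slab there, its area ratios are at most $1+\epsilon$ if $c'$ and $\lambda$ are small. The local regularity theorem applies (cf.\ the proof of the halfspace convergence theorem in \cite{HK}).
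\end{proof}

It remains to show that the zipper does not pinch off ahead of its tip. The barriers cannot detect this, so we use the gradient of the arrival time,
\[
\m\doteqdot-\nu/H .
\]
Both $H$ and the components of $\nu$ solve the linearised flow. Writing $\nabla^M$ and $\Delta^M$ for the intrinsic operators, we therefore have
\begin{equation}\label{eq:D}
\D\m=0,\qquad\D\doteqdot\partial_t-\Delta^M-2\nabla^M\log H\cdot\nabla^M .
\end{equation}

\begin{proposition}[Zipper estimate]\label{prop:zipper}
At points of $M_t\cap\B_r$ with $s\ge-3$,
\[
c\lambda|z|^5\le H^{-1}\le Cz^4 .
\]
Moreover, $H^{-1}\ge c|y|z^2$ if $|y|\ge|z|^{11/4}$, and $|\m\cdot e_z|\le C|z|^5$ otherwise.
\end{proposition}

\begin{proof}
Call a point of this region an \emph{entrance point} if $s=-3$ or $t=t_0$. We claim that, at entrance points,
\begin{equation}\label{eq:entrance}
|\m|\le Cz^4,\qquad\m'=c_*\nabla'T_0+O(\vartheta^{7/4}z^4)\quad\text{with }c_*\in[\tfrac13,2],
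\end{equation}
where $\m'$ is the $X'$-component. For $M_{t_0}$ and $\wt M_t$, this follows from \eqref{eq:tip} and $\m=-D\Phi/\tr D^2\Phi$. Near $s=-3$, the distance from $M_t$ to $\wt M_t$ is $O(\vartheta^2w)$ by \eqref{eq:kappasmall}. By Lemma \ref{lem:regular} and interpolation, the two are $O(\vartheta^{7/4})$-close in $C^2$ at scale $w$. This proves \eqref{eq:entrance}. By Lemma \ref{lem:outer}, \eqref{eq:entrance} also holds wherever $\rho\ge r/2$.

By continuity, it suffices to prove the proposition at a point $(X_0,\xi_0,t)$ with $\rho\le r/2$ under the assumption that
\begin{equation}\label{eq:boot}
|z|^{5.01}\le|\m|\le|z|^{3.99}
\end{equation}
in the region up to time $t$. Let $\mathcal Z$ be the part of the region where $|X'-X_0'|\le|z_0|^{2.9}$, up to time $t$. On $\mathcal Z$ set
\[
S\doteqdot4|z_0|^{7.98}-|\m|^2,\qquad\Upsilon\doteqdot\sum_i\cosh\big(k(X'-X'_0)_i\big),\qquad k\doteqdot|z_0|^{-2.96}.
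\]
Let $b\doteqdot|\nabla^M\log H|$. By \eqref{eq:D},
\[
\D S=2|\nabla^M\m|^2=2|A|^2/H^2+2|\m|^2b^2\ge2/n+2|\m|^2b^2 .
\]
Since $|\nabla^MS|=2|\m|^2b\le CSb$, it follows that
\[
\frac{\D(S\Upsilon)}\Upsilon\ge\frac2n+2|\m|^2b^2-CkSb-Ck^2S\ge\frac2n-\frac{Ck^2S^2}{|\m|^2}\ge\frac2n-C|z_0|^{0.02}>0 .
\]
On the lateral boundary of $\mathcal Z$, $\Upsilon\ge\exp(c|z_0|^{-0.06})$. So, for every unit vector $e$, the maximum principle shows that $\m\cdot e$ at the given point is at most its supremum over the entrance points of $\mathcal Z$, up to a negligible error. In particular $|\m|\le Cz_0^4$.

If $|y_0|\le|z_0|^{11/4}$, then $\vartheta^{7/4}z^4=O(|z|^{4+21/16})$ on $\mathcal Z$. By \eqref{eq:T0} and \eqref{eq:entrance}, $-\m\cdot e_z/(\lambda z_0^5)$ then lies between two positive constants at the entrance points, and hence at the given point. If $|y_0|\ge|z_0|^{11/4}$, then $\vartheta\approx|y_0|/z_0^2$ on $\mathcal Z$. Since $\vartheta$ is small, we obtain $\m\cdot y_0/|y_0|\ge c|y_0|z_0^2$ in the same way. These are the asserted bounds, and they improve \eqref{eq:boot}.
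\end{proof}

Where $s\ge-3$ we have $|t|\le2\lambda z^6$. So the three results above give
\begin{equation}\label{eq:rate}
H\le C|t|^{-5/6}\qquad\text{as long as the flow is trapped.}
\end{equation}

\section{The unstable modes}\label{sec:shooting}

By Proposition \ref{prop:barriers}, the flow can only escape through one of the two cores. We now show that in each core it is governed by an Ornstein--Uhlenbeck operator. Let $\varsigma\doteqdot-\log|t|$, and define
\begin{align*}
\mathcal A_1&\doteqdot\Delta-\tfrac12X\cdot\nabla+N_1&&\text{on }\R^n,\\
\mathcal A_2&\doteqdot\Delta'-\tfrac12X'\cdot\nabla'-\tfrac\alpha3\,y\cdot\nabla_y+N&&\text{on }\R^{n-1}.
\end{align*}
These operators are self-adjoint on Gaussian $L^2$ spaces, with discrete spectrum and polynomial eigenfunctions. We choose the real numbers $N$ and $N_1$ so that zero is not an eigenvalue. Eigenfunctions with positive eigenvalue have degree less than $2N_1$ and $2N$ respectively.

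Suppose that the flow is trapped up to time $t$. For $|X|\le3\varsigma$, set
\[
U_1(X,\varsigma)\doteqdot|t|^{-N_1}\big(\tfrac2\pi u-W\big)\big(\sqrt{|t|}X,t\big).
\]
There is no rim in this region, and $|U_1|\le F_{N_1}(|X|^2)$. Interior estimates show that $|\nabla u|\le C\varsigma^2|t|^{1/2}$, and that the derivatives of $U_1$ are bounded by powers of $\varsigma$. Subtracting the equations for $u$ and $W$ gives
\begin{equation}\label{eq:U1}
\partial_\varsigma U_1=\mathcal A_1U_1+O(|t|^{1/4})\qquad\text{for }|X|\le2\varsigma .
\end{equation}

We turn to the rim core. Let $R\doteqdot|t|^{1/3}$ and $\omega\doteqdot(3|t|)^{2/3}$. Consider the part of $\wt M_t$ where
\[
x>0,\qquad|X'|\le3\varsigma\sqrt{|t|},\qquad E\ge R^{3/2}.
\]
On it, $x^3=3|t|(1+O(R^{1-}))$ and $w=\omega(1+O(R^{1-}))$. We use the coordinates $(\sigma,X')$, where $\tanh\sigma=\sin\zeta$ and $\sech\sigma=E$. The inward speed of $\wt M_t$ is
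\[
V=\omega^{-1}\sech\sigma\,\big(1+O(R^{1-}+R^2\cosh\sigma)\big).
\]
Write $M_t$ as the normal graph of $\varphi V$ over $\wt M_t$. The barriers correspond to $\varphi=\pm(1+o(1))\chi$. Define
\[
\bar\varphi(X',t)\doteqdot\frac1\pi\int_{\cosh\sigma\le R^{-3/2}}\varphi\sech\sigma\,d\sigma,\qquad U_2(X',\varsigma)\doteqdot|t|^{-N}\bar\varphi\big(\sqrt{|t|}X',t\big).
\]

\begin{lemma}\label{lem:core}
In the rim core, $\varphi=\bar\varphi+o(|t|^N)$. For $|X'|\le2\varsigma$,
\begin{equation}\label{eq:U2}
\partial_\varsigma U_2=\mathcal A_2U_2+f_0+\dvg f_1,\qquad|f_0|+|f_1|\le CR^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
We measure $\varphi$ in units of $|t|^N$. By Lemma \ref{lem:regular} and Schauder estimates, $\varphi$ and all its derivatives with respect to $\partial_\sigma$ and $\omega\nabla'$ are $O(R^{0-})$. This holds up to time $t_0$, by the form of the initial data.

The functions $\varphi V$ and $V$ solve the linearised flow on $\wt M_t$, up to quadratic terms and the residual of Proposition \ref{prop:formal}. These errors are $O(R^{-C}(|t|^{2N}+R^{N_2}))$ with $C$ independent of $N$. Define $\D$ as in \eqref{eq:D}, using $\wt M_t$ and $V$. For large $N$, we then have $\D\varphi=O(1)$ in our units, together with its scaled derivatives.

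By \eqref{eq:jets}, at scale $\omega$ the hypersurface $\wt M_t$ is within $O(R^{1-})$ of the Grim hyperplane which moves in the direction $\nabla T/w$. By Lemma \ref{lem:eikonal},
\[
\nabla'T/w=(\alpha y/x,0)+O(R^{1-})=O(R^{1/2-}).
\]
On that Grim hyperplane $\omega\sigma$ is arclength, $\D\sigma=\omega^{-2}\tanh\sigma$, and $\D X'=2\omega^{-1}\tanh^2\!\sigma\,\nabla'T/w$. Hence
\begin{multline}\label{eq:phi}
\varphi_t=\omega^{-2}\big[(1+\epsilon_1)\varphi_{\sigma\sigma}-(\tanh\sigma+\epsilon_2)\varphi_\sigma\big]+\Delta'\varphi-\nabla'^2\varphi(\nu',\nu')\\
+\omega^{-1}b_1\cdot\nabla'\varphi_\sigma-\frac{2\alpha\tanh^2\sigma}{3|t|}\,y\cdot\nabla_y\varphi+b_2\cdot\nabla'\varphi+O(1).
\end{multline}
The coefficients are smooth expressions in the symbols of Proposition \ref{prop:formal}. Together with their $\sigma$-derivatives, they satisfy
\begin{gather*}
\epsilon_i=O(R^{1-}+R^2\cosh\sigma),\qquad\nu',\,b_1=O(R^{1/2-}),\qquad b_2=O(R^{-1-}),\\
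\nabla'\nu',\,\nabla'b_1=O(R^{-1-}),\qquad\nabla'b_2=O(R^{-5/2-}).
\end{gather*}

Differentiating \eqref{eq:phi}, we find that $v\doteqdot\varphi_\sigma$ satisfies
\[
\omega^2(v_t-\Delta'v)=v_{\sigma\sigma}-\tanh\sigma\,v_\sigma-\sech^2\!\sigma\,v+O(R^{1/2-}).
\]
The operator in $\sigma$ on the right sends $\cosh^{1/2}\sigma$ to at most $-\frac14\cosh^{1/2}\sigma$. So $R^{1/2-\epsilon}\cosh^{1/2}\sigma$ is a supersolution. It dominates $|v|$ at time $t_0$ and where $\cosh\sigma=R^{-3/2}$. Apply the maximum principle on a cylinder of radius $\varsigma^2\omega$ in $X'$ and duration at most $\varsigma^2\omega^2$. Because of the decay rate $\frac14$, the rest of its parabolic boundary contributes only $O(\e^{-c\varsigma^2})\cosh^{1/2}\sigma$ at the centre. After interpolation we obtain
\begin{equation}\label{eq:gap}
|\varphi_\sigma|+|\varphi_{\sigma\sigma}|+|\varphi-\bar\varphi|=O(R^{1/2-})\cosh^{1/2}\sigma .
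\end{equation}
This proves the first claim.

Now integrate \eqref{eq:phi} against $\pi^{-1}\sech\sigma\,d\sigma$. The expression $\sech\sigma\,(\varphi_{\sigma\sigma}-\tanh\sigma\,\varphi_\sigma)$ is a derivative, so its contribution is a boundary term of size $O(R^{-5/2-})$. By \eqref{eq:gap}, the terms containing $\epsilon_i$ have the same size. The mean of $2\tanh^2\sigma$ is $1$. In the terms containing $\nu'$, $b_1$, $b_2$ or $\varphi-\bar\varphi$, we move one $X'$-derivative outside. The result is
\[
\bar\varphi_t=\Delta'\bar\varphi-\frac\alpha{3|t|}\,y\cdot\nabla_y\bar\varphi+O(R^{-5/2-})+\dvg O(R^{-1-}).
\]
Since $|t|=R^3$, rescaling gives \eqref{eq:U2}.
\end{proof}

Let $U\doteqdot\big(\beta(|X|/\varsigma)U_1,\ \beta(|X'|/\varsigma)U_2\big)$ and $\mathcal A\doteqdot\mathcal A_1\oplus\mathcal A_2$. Let $\mathcal V$ be the finite dimensional space spanned by the symmetric eigenfunctions of $\mathcal A$ with positive eigenvalue. Write $U=U_++U_-$, where $U_+$ is the orthogonal projection onto $\mathcal V$. From now on we take $\Pi=(\Pi_1,\Pi_2)\in\mathcal V$ with $\|\Pi\|\le2\delta$.

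While the flow is trapped, $U_1$ and $U_2$ are bounded by fixed polynomials. So \eqref{eq:U1} and \eqref{eq:U2} give
\begin{equation}\label{eq:U}
\partial_\varsigma U=\mathcal AU+o(1)\ \text{ in }H^{-1},\qquad U|_{t=t_0}=\Pi+o(1)\ \text{ in }L^2,
\end{equation}
where the norms are Gaussian. The energy estimate and the spectral gap then show that $\|U_-\|=o(1)$, uniformly in time.

\begin{lemma}\label{lem:continue}
If $\delta$ is small, then the flow exists and is strictly trapped for as long as $t<0$ and $\|U_+\|\le3\delta$.
\end{lemma}

\begin{proof}
Suppose that the flow is strictly trapped, with $\|U_+\|\le3\delta$, on $[t_0,t_1)$, where $t_1<0$. By \eqref{eq:rate} it extends smoothly past $t_1$.

We first check that it remains a double graph. Near $\rho=r$, this follows from Lemma \ref{lem:outer}. On the upper half of the hypersurface, $\nu\cdot e_\xi$ is a nonnegative solution of the linearised flow which vanishes on the rim. So it is positive off the rim and has nonzero derivative on it. Thus the projection of the upper half to $\R^n$ is locally injective. Injectivity could first fail only through two points of the rim meeting, which the strong maximum principle forbids. The sign condition on $u$ is preserved by the maximum principle for $\xi$.

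Suppose that the graph of $u$ touches that of $u^\pm$ at time $t_1$. This does not happen at $\rho=r$, where the barriers stay a fixed distance from $M_*$. If $E^\pm$ vanishes near the point of contact, then $\pm\mathcal M[W^\pm]\le0$ there. Otherwise $\pm\Phi^\pm$, restricted to the flow, attains a first zero minimum, so that $\pm\mathcal N^\pm\le0$. By Proposition \ref{prop:barriers}, the point lies in one of the cores.

By Lemma \ref{lem:core}, it follows that $|U_1|\ge c$ or $|U_2|\ge c$ somewhere in a fixed ball, with $c$ independent of $\delta$. But local boundedness for \eqref{eq:U1} and \eqref{eq:U2} gives $|U_i|\le C\delta+o(1)$ on that ball. This is a contradiction. So the flow is strictly trapped at time $t_1$, and hence slightly beyond it.
\end{proof}

\begin{proposition}\label{prop:shoot}
There is a choice of $\Pi$ for which the flow is trapped on $[t_0,0)$.
\end{proposition}

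\begin{proof}
If not, then by Lemma \ref{lem:continue} every $\Pi$ has a first time $t_*(\Pi)\in[t_0,0)$ at which $\|U_+\|\ge\delta$. By \eqref{eq:U}, $\|U_+\|$ is strictly increasing whenever it equals $\delta$. So $t_*$ is continuous in $\Pi$. Then $\Pi\mapsto U_+/\|U_+\|$, evaluated at $t_*(\Pi)$, is a continuous map from the ball $\{\|\Pi\|\le2\delta\}$ in $\mathcal V$ to the unit sphere. On the boundary, $t_*=t_0$ and the map is close to $\Pi/\|\Pi\|$, so it has degree one. This is impossible.
\end{proof}

\section{The singularity models}\label{sec:models}

We use three known facts to identify the limits. Blow-up limits of compact, immersed, mean convex flows satisfy $A\ge0$ \cite{HS}. The arrival time of a convex ancient solution is concave \cite[Proposition 3.2]{BLL}. A complete translating graph over a strip in $\R^2$ is either a (possibly tilted) Grim plane or a flying wing \cite[Theorem 7.1]{HIMW}.

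\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\{M_t\}_{t\in[t_0,0)}$ be the flow given by Proposition \ref{prop:shoot}.

By the results of Section \ref{sec:curvature}, the curvature is bounded away from the origin and $H\le C|t|^{-5/6}$. The barriers force the rim to cross the $z$-axis at a point with $|s|\le3$, where $\lambda z^6\approx|t|$. By symmetry $\nu=\pm e_z$ there, so Proposition \ref{prop:zipper} gives $H\ge c|z|^{-5}$. This proves \eqref{it:rate}.

Let $e_1$ be a unit vector in the $y$-space, and take $\upsilon\ge0$ so small that $\Theta(0,\upsilon e_1,1)<\lambda$. Define $\theta$ by $\sin\theta=(\partial_{y_1}\Theta/w)(0,\upsilon e_1,1)$. Then $\theta=0$ exactly when $\upsilon=0$, and every small $\theta>0$ arises in this way. Choose $z_j\downarrow0$ and set
\[
X_j\doteqdot(0,\upsilon z_j^2e_1,z_j),\qquad w_j\doteqdot w(X_j),\qquad t_j\doteqdot T(X_j).
\]
Then $-t_j/w_j^2\to\infty$. Consider the flows $w_j^{-1}\big(M_{t_j+w_j^2t}-(X_j,0)\big)$. By \eqref{eq:jets}, the same rescalings of $\wt M_t$ converge to the level sets $\{\Psi=t\}$ of
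\[
\Psi\doteqdot y_1\sin\theta+\log\cos\xi-\log\big(2\cosh(x\cos\theta)\big),\qquad|\xi|<\tfrac\pi2 .
\]

If $\upsilon=0$, then $\vartheta\to0$. By \eqref{eq:kappasmall}, both barriers converge for $t\le-3$ to $\{\cos\xi=2\e^t\cosh x\}$. So do the rescaled flows, and the convergence is smooth by Lemma \ref{lem:regular}. Up to a translation in time, the limit is the product of the Angenent oval with $\R^{n-1}$. This proves \eqref{it:oval}.

If $\upsilon>0$, then Lemma \ref{lem:regular}, Proposition \ref{prop:zipper} and $|A|\le CH$ bound the curvature of the rescaled flows uniformly. A subsequence converges smoothly to an eternal solution with $A\ge0$ and bounded curvature. The time shifts $\kappa^\pm/w_j^2$ are bounded on the barriers, so the limit lies between the level sets $\{\Psi=t\pm C\}$. In particular it contains no hyperplane. By the strong maximum principle it has $H>0$, and so it is the boundary, with multiplicity one, of a region whose components are convex. There is only one component, because the components persist and grow backwards in time, while the one containing $\{\Psi>t+C\}$ exhausts the slab.

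The arrival time $\mathcal T$ of the limit is therefore concave, and $|\mathcal T-\Psi|\le C$. On each line parallel to the $X'$-space, the concave function $\mathcal T-y_1\sin\theta$ is bounded, and hence constant. So the limit is the product of $\R^{n-2}$ with a surface in $(x,\xi,y_1)$-space which translates with speed $1/\sin\theta$. This surface is a complete graph over the strip $\{|\xi|<\frac\pi2\}$. Its height tends to infinity as $x\to\pm\infty$, so it is not a Grim plane. After scaling to unit speed, it is the flying wing of width $\pi/\sin\theta$. This proves \eqref{it:wing}.
\end{proof}

\end{document}
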